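# A geometric Littlewood–Richardson rule for Lagrangian and orthogonal Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Vakil's geometric Littlewood–Richardson rule to the Lagrangian and maximal orthogonal Grassmannians. An explicit sequence of degenerations breaks any Richardson variety into Schubert varieties, and we determine every intermediate component and multiplicity. We deduce positive Littlewood–Richardson rules for the equivariant cohomology of both spaces and for the equivariant K-theory of the orthogonal Grassmannian. We also prove that every Lagrangian Schubert problem has an instance with only real solutions.

## 1. Introduction

### Previous results

Vakil [V1] degenerates the intersection of two opposite Schubert varieties in an ordinary Grassmannian, in explicit steps, to a union of Schubert varieties. In [V2] he deduces reality and transversality theorems. He asks for a similar rule for other groups, and for equivariant and K-theoretic versions [V1, Questions (a) and (c) of the arXiv version].

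The strongest extensions I know remain in type A. Coskun [C] treats two-step flag varieties. Knutson [Kn] treats interval positroid varieties in equivariant K-theory. Pechenik and Yong [PY] give a tableau rule for the equivariant K-theory of ordinary Grassmannians.

For the Lagrangian Grassmannian LG and the maximal orthogonal Grassmannian OG, the following is known.

- There are non-equivariant combinatorial rules in cohomology [St, Pr, HMP2] and in the K-theory of OG [BR, CTY].
- There are equivariant Pieri rules [LR]. General equivariant structure constants are positive for geometric reasons [Gr, AGM]. Finding a combinatorial rule for them is posed as an unsolved problem in [RYY].
- Every Schubert problem on OG can have all its solutions real [Pu]. Sottile [So] raised the same question for LG and suggested that the answer might be negative.

### New results

- **Theorem A** is a geometric Littlewood–Richardson rule for OG in every characteristic, with all multiplicities 1, and for LG in characteristic not 2, with multiplicities 1 and 2.
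- **Theorem B** gives manifestly positive rules for all structure constants of $H_T^*(\mathrm{LG})$, $H_T^*(\mathrm{OG})$ and $K_T(\mathrm{OG})$.
- **Theorem C** answers Sottile's question affirmatively. It also holds over $p$-adic fields and large finite fields, and gives transversality in positive characteristic.

To my knowledge all three are new. I do not obtain a rule for the K-theory of LG, or for non-maximal isotropic Grassmannians.

The use of root-subgroup limits and their sweeps follows Knutson. The combinatorial moves are Incitti's covering relations [I], which also govern the transition formulas of [HMP1, MP2]. The proof of Theorem C refines Vakil's Schubert induction by tracking square classes.

## 2. The rule

### 2.1. The varieties

Let $F$ be a field and $n\ge2$. Geometric statements refer to the algebraic closure of $F$. Write vectors of $F^{2n}$ as $\xi=(y,x)$ with $y,x\in F^n$. Put $E[a,b]=\langle e_a,\dots,e_b\rangle$, which is zero if $a>b$. We treat two cases together.

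- **Type C.** Here $\operatorname{char}F\neq2$, $G=Sp_{2n}$, and $X$ is the Lagrangian Grassmannian of the form $y\cdot x'-x\cdot y'$. Put $\epsilon=\delta=1$.
- **Type D.** Here $G=SO_{2n}$, and $X$ is the family of maximal isotropic subspaces of the quadratic form $y\cdot x$ that contains $E[1,n]$. Put $\epsilon=-1$ and $\delta=0$. This case also covers $\mathrm{OG}(n-1,2n-1)\cong X$.

The diagonal torus $T$ acts on $e_i$ with weight $t_i$, where $t_{n+i}=-t_i$.

An *index set* is a subset $I=\{i_1<i_2<\cdots\}$ of $[n]$, with $|I|\equiv n\pmod 2$ in type D. For an index set $K=\{k_1<k_2<\cdots\}$, write $[n]\setminus K=\{k'_1<k'_2<\cdots\}$. The Schubert and opposite Schubert varieties are
$$X_I=\{V:\dim V\cap E[1,i_r]\ge r\ \ \forall r\},\qquad X^K=\{V:\dim V\cap E[n+1,n+k'_r]\ge r\ \ \forall r\}.$$
Their codimensions are $\sum(n-i_r+\delta)$ and $\sum(n-k'_r+\delta)$. The Richardson variety $X_I\cap X^K$ is nonempty exactly when $|K|\ge|I|$ and $k_r\le i_r$ for all $r\le|I|$. It is then reduced, irreducible and of the expected dimension.

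A *step* is a pair $(p,q)$ with $n<q\le2n$ and $q-n<p\le q$, where $p<q$ in type D. Order the steps first by $q$ and then by $p$. Throughout, $a=q-n$.

Let $u_{pq}(t)\in G$ be the root subgroup with $e_a\mapsto e_a+te_p$. If $p<q$, it also sends $e_{\bar p}\mapsto e_{\bar p}\pm te_q$, where $\bar p=p\pm n\in[2n]$. It fixes the other basis vectors. Its root is
$$\alpha_{pq}=t_p+t_q.$$
These are the roots of the Borel subgroup $B^-$ stabilizing the $X^K$, each listed once. We degenerate by applying $\lim_{t\to\infty}u_{pq}(t)$ for each step in turn.

### 2.2. States

An *involution* means an involution of $[4n]$, without fixed points in type D. A *cycle* of $z$ is a pair $(c,d)$ with $c\le d=z(c)$. It is an *arc*, of length $d-c$, if $c<d$. Put
$$\kappa_z(i,j)=\#\{e\le i:z(e)>j\},\qquad \ell(z)=\sum_{\text{arcs }(c,d)}(d-c-1+\delta)-\operatorname{cr}(z),$$
where $\operatorname{cr}(z)$ counts crossing pairs of arcs.

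A family of arcs is *trivial* if it is empty (type C), or if its intervals $[c,d]$ are pairwise disjoint (type D). A *tail arc* is an arc with $c\le2n<d$. For $n<q\le2n+1$, call $z$ a *$q$-prestate* if the following hold.

- **(H)** The arcs inside $[1,q-1]$ form a trivial family.
- **(T)** The tail arcs end at $2n+1,\dots,2n+m$ for some $m\ge 0$, and $z(2n+1)<\dots<z(2n+m)$. The arcs inside $[2n+1,4n]$ form a trivial family.

A *state* is a prestate whose arcs all have length at most $n$. For a prestate $z$, define the reduced closed subscheme
$$\Pi_z=\{V\in X:\ \dim V\cap E[j-n+1,i]\ge\kappa_z(i,j)\ \text{ for } i\le j,\ n\le j\le2n\}.$$

**Initial states.** If $X_I\cap X^K\ne\emptyset$, let $z_{IK}$ have the arcs $(i_r,n+k_r)$ for $r\le|I|$ and all the arcs $(n+k'_r,2n+r)$. The remaining points are fixed in type C and paired consecutively in type D.

**Final states.** A state is *final* if it is a $(2n+1)$-prestate. Its *output* is the index set $J$ whose complement is $\{c-n:(c,d)\text{ a tail arc}\}$.

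**The step of a state.** Let $z$ be a non-final state, and take the largest $q$ for which it is a $q$-prestate. Then $z$ has an arc $(h,q)$. Let $p$ be the least integer with $p>h$ and $z(p)\le q$. In type D, maximality of $q$ forces $p<q$. Thus $(p,q)$ is a step, which we call the *step of $z$*.

The *sweep* $v$ of $z$ is obtained by conjugating $z$ by the transposition $(h\ p)$ if $p<q$, and by deleting the arc $(h,q)$ if $p=q$. In both cases $(p,q)$ is a cycle of $v$.

### 2.3. Moves

Let $(p,q)$ be a cycle of any involution $v$. Call $j>q$ a *record* if $v(j)>p$ and no $e$ with $q<e<j$ satisfies $p<v(e)<v(j)$. Put $c=v(j)$.

A record is *admissible* if it fits a row of the following table. In type D only M1 and M2 are allowed. The involution $v_j$ is obtained by replacing the cycles $\{p,q\}$ and $\{c,j\}$ with the listed arcs. Points left over become fixed.

| move | position | new arcs | multiplicity $\mu_j$ |
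|---|---|---|---|
| M1 | $p<c<q<j$ | $(p,j),(c,q)$ | 1 |
| M2 | $p<q<j<c$ | $(p,j),(q,c)$ | 1 |
| M3 | $p\le q<j=c$ | $(p,j)$ | 1 |
| M4 | $p\le q<c<j$ | $(p,j)$ | 2 |

If $z$ has step $(p,q)$ and sweep $v$, its *children* are those $v_j$ that are states.

In type D we also combine moves. Let $S=\{j_1<\dots<j_s\}$ be a nonempty set of admissible records, and put $c_r=v(j_r)$, so that $c_1>\dots>c_s>p$. Define $v_S$ by replacing the $s+1$ distinct arcs $\{p,q\},\{c_1,j_1\},\dots,\{c_s,j_s\}$ with
$$\{c_1,q\},\ \{c_2,j_1\},\ \dots,\ \{c_s,j_{s-1}\},\ \{p,j_s\}.$$
Put $\tau(z)=\sum t_c$, summed over the tail arcs $(c,d)$ of $z$, and put $\beta_S=\alpha_{pq}+\tau(v)-\tau(v_S)$.

### 2.4. The theorems

**Theorem A.** *For every state $z$, the variety $\Pi_z$ is irreducible of codimension $\ell(z)$.*

1. *$\Pi_{z_{IK}}=X_I\cap X^K$. If $z$ is final with output $J$, then $\Pi_z=X^J$.*
2. *If $z$ is final or its step is later than $(p,q)$, then $\Pi_z$ is stable under $u_{pq}$.*
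3. *If $z$ has step $(p,q)$ and sweep $v$, then $\Pi_v$ is the closure of $\bigcup_tu_{pq}(t)\Pi_z$. As cycles,*
$$\lim_{t\to\infty}u_{pq}(t)\,\Pi_z=\sum_{\text{children }v_j}\mu_j\,\Pi_{v_j}.$$
*The sweep and the children are final or have later steps.*
4. *In type D over $\mathbb C$, the flat limit in (3) is reduced.*

A *game* for $(I,K)$ is a sequence of states from $z_{IK}$ to a final state. Each state is followed by its sweep, with weight $\alpha_{pq}$, or by a child $v_j$, with weight $\mu_j$.

In a *K-game* (type D), each state is followed by its sweep, with weight $1-e^{-\alpha_{pq}}$, or by a state $v_S$, with weight $(-1)^{|S|-1}e^{-\beta_S}$.

The weight of either kind of game is the product of its weights. There are no games if $X_I\cap X^K=\emptyset$.

**Theorem B.** *Let $F=\mathbb C$.*

1. *In $H_T^*(X)$, the coefficient of $[X_K]$ in $[X_I][X_J]$ is the total weight of the games for $(I,K)$ with output $J$.*
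2. *In type D, the coefficient of $[\mathcal O_{X_K}]$ in $[\mathcal O_{X_I}][\mathcal O_{X_J}]\in K_T(X)$ is the total weight of the K-games for $(I,K)$ with output $J$.*
3. *Each weight in (2) is $(-1)^{\operatorname{codim}X_I+\operatorname{codim}X_J+\operatorname{codim}X_K}$ times a product of factors $e^{-\alpha}-1$ and $e^{-\alpha}$, where each $\alpha$ is a root of $B^-$.*

So each individual game is positive in the sense of [Gr] or [AGM].

A field $F$ is *large* if every $F$-scheme of finite type with an $F((s))$-point has an $F$-point [Po]. Algebraically closed fields, $\mathbb R$, $\mathbb Q_p$ and pseudofinite fields are large.

**Theorem C.** *Let $F$ be large, with $\operatorname{char}F\ne2$ in type C. For every $r$ there are $g_1,\dots,g_r\in G(F)$ such that, whenever $\sum_i\operatorname{codim}X_{I_i}=\dim X$, the intersection $\bigcap_i g_iX_{I_i}$ is transverse and all its points are $F$-rational.*

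For fixed $n$ and $r$ the conclusion is first-order. Taking ultraproducts, it therefore holds over all sufficiently large finite fields, of odd order in type C.

**Example.** In type C take $n=3$, $I=\{2\}$ and $K=\{1,2\}$. The nontrivial degenerations are
$$(24)(67)\to(35)(67)\to2\,(47)+(46)(57),\qquad(46)(57)\to(57)(68).$$
In the usual indexing by strict partitions, this gives $\sigma_2\sigma_1=2\sigma_3+\sigma_{21}$.

## 3. Orbits of symmetric and alternating matrices

Let $\mathcal M$ be the variety of invertible $4n\times4n$ matrices that are symmetric (type C) or alternating (type D). The invertible upper triangular matrices form a group $\mathbf B$, acting by $A\mapsto b^{\mathsf T}Ab$. Put
$$\mathcal K_A(i,j)=\{x\in F^i\subset F^{4n}:(Ax)_1=\dots=(Ax)_j=0\},\qquad\kappa_A(i,j)=\dim\mathcal K_A(i,j).$$
We use two known facts.

**(F1)** The Bruhat order on involutions is given by $v\le w\iff\kappa_v\le\kappa_w$. It is graded by $\ell$. The covers of $v$ are exactly the $v_j$ of §2.3, as $(p,q)$ runs over all cycles of $v$. See [I] and [HMP1, §§3–4].

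**(F2)** By Gaussian elimination, each $A\in\mathcal M(F)$ equals $b^{\mathsf T}Wb$, where $b\in\mathbf B(F)$ and $W$ is a monomial matrix supported on the graph of an involution $w$. Its entries are $1$ above the diagonal and scalars $\eta_e\ne0$ at the fixed points $e$. Then $\kappa_A=\kappa_w$. These matrices $A$ form one geometric orbit $O_w$, whose closure is $Z_w=\{A:\kappa_A\ge\kappa_w\}$. See [RS]. The closure statement also follows, in every allowed characteristic, from (F1) and the curves of Lemma 1.

Let $D(w)=\{(i,j):w(i)>j,\ w(j)>i\}$ be the Rothe diagram. It has $\ell(w)$ boxes with $i\le j$ in type C, and $\ell(w)$ boxes with $i<j$ in type D. Hence
$$\operatorname{inv}(w)=2\ell(w)-\epsilon\cdot\#\{\text{arcs of }w\}.\tag{1}$$

Let $N_W\subset\mathcal M$ be the affine space of matrices that agree with $W$ outside $D(w)$. It meets $O_w$ only in $W$, and the determinant is constant on it. As $\gamma$ runs over upper triangular matrices, $\gamma^{\mathsf T}W+W\gamma$ runs over all symmetric (respectively alternating) matrices vanishing on $D(w)$. So $\mathbf B\times N_W\to\mathcal M$ is smooth along $\mathbf B\times\{W\}$, and $O_w$ has codimension $\ell(w)$.

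For a cycle $(c,d)$ of $w$, define the *pivot* on $O_w$ by
$$\varphi_{cd}(A)=(Ax)_d/x_c,\qquad x\in\mathcal K_A(c,d-1),\quad x_c\ne0.$$
By (F2), it is a well-defined unit on $O_w$, and
$$\varphi_{cd}(b^{\mathsf T}Ab)=b_{cc}b_{dd}\,\varphi_{cd}(A),\qquad\varphi_{ee}(W)=\eta_e.\tag{2}$$

**Lemma 1.** *Let $w=v_j$ arise from a cycle $(p,q)$ of $v$. Put $\Delta=\{p,q,c,j\}$, and number its elements $1,2,\dots$ in increasing order. The matrices in $\Gamma=N_W\cap Z_v$ agree with $W$ except in the entries listed below and their transposes. Here $\zeta$ is a free parameter, and the matrices with $\zeta\ne0$ lie in $O_v$.*

| move | $v\to w$ on $\Delta$ | entries | pivots of $v$ |
|---|---|---|---|
| M1 | $(13)(24)\to(14)(23)$ | $A_{13}=\zeta$ | $\varphi_{pq}=\pm\zeta$ |
| M2 | $(12)(34)\to(13)(24)$ | $A_{12}=\zeta$ | $\varphi_{pq}=\pm\zeta$ |
| M3, $p<q$ | $(12)\to(13)$ | $A_{12}=\zeta$ | $\varphi_{pq}=\zeta,\ \varphi_{jj}=\eta_q/\zeta^2$ |
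| M3, $p=q$ | $\mathrm{id}\to(12)$ | $A_{11}=\zeta$ | $\varphi_{qq}=\zeta,\ \varphi_{jj}=-1/\zeta$ |
| M4, $p<q$ | $(12)(34)\to(14)$ | $A_{12}=\zeta,\ A_{13}=\pm\zeta\sqrt{-\eta_c/\eta_q}$ | $\varphi_{pq}=\zeta$ on both branches |
| M4, $p=q$ | $(23)\to(13)$ | $A_{12}=\zeta,\ A_{11}=\zeta^2/\eta_c$ | $\varphi_{qq}=\zeta^2/\eta_c$ |

*Proof.* First drop the symmetry condition. The matrices that agree with $W$ outside $D(w)$ and satisfy $\kappa\ge\kappa_v$ form a Kazhdan–Lusztig variety of type A, that is, the intersection of a Schubert variety with an opposite cell. It is irreducible of dimension $\operatorname{inv}(w)-\operatorname{inv}(v)$.

Since $\kappa$ is additive over the blocks indexed by $\Delta$ and its complement, this variety contains the corresponding variety for $v|_\Delta$ and $w|_\Delta$, extended by $W$. For both pairs, $\ell$ increases by 1 and the number of arcs changes by the same amount. By (1) the two varieties have the same dimension, so they coincide.

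Now restore symmetry and compute on $\Delta$. In type C, the rank conditions of $v$ give the following equations on $N_W$, in the order of the table:

- $A_{11}=A_{12}=A_{22}=0$;
- $A_{11}=A_{22}=0$;
- $A_{11}=0$;
- no equation;
- $A_{11}=0$ and $\eta_cA_{12}^2+\eta_qA_{13}^2=0$;
- $\eta_cA_{11}=A_{12}^2$.

In type D only the first two rows occur, and the diagonal entries vanish already. The pivots follow directly from their definition. ∎

For a nonzero rational function $\varphi$, let $\operatorname{div}_0\varphi$ be the pushforward of the cycle of the fibre over $0$ of the closure of its graph. This operation commutes with smooth pullback. It does not change when $\varphi$ is multiplied by a unit.

**Lemma 2.** *On $Z_v$ we have $\operatorname{div}_0\varphi_{pq}=\sum_j\mu_jZ_{v_j}$, summed over the admissible records for $(p,q)$.*

*Proof.* The pivot is a unit on $O_v$, so only covers $w$ of $v$ can contribute. By smoothness and (2), the coefficient of $Z_w$ can be computed on the curve $\Gamma$ at $W$.

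Consider the move producing $w$. By the table, the pivot of the cycle at which the move is made vanishes to total order $\mu_j$ on the branches of $\Gamma$. Pivots of cycles outside $\Delta$ are constant. The determinant is constant too, and equals $\pm\prod_{\text{arcs}}\varphi_{cd}^2\prod_{\text{fixed}}\varphi_{ee}$. So the pivot of the other cycle in $\Delta$ has a pole on every branch. Thus $\varphi_{pq}$ contributes exactly for the moves made at $(p,q)$. ∎

## 4. Proof of Theorem A(1)–(3)

### 4.1. Combinatorial preliminaries

**Lemma 3.** *Let $z$ have step $(p,q)$ and sweep $v$. Then $v$ is a state, and $v$, $v_j$ and $v_S$ are $q$-prestates. Those that are states are final or have later steps.*

*Proof.* The arcs of $z$ and $v$ ending after $q$ agree, so $v$ satisfies (T). In type C, $v$ has no arc inside $[1,q-1]$. In type D, the arcs inside $[1,q-1]$ change only by moving the endpoint $p$ to $h$, and it passes no other endpoint of such an arc. So (H) holds. In type D the new arc $\{h,z(p)\}$ is shorter than $(h,q)$ or shorter than $\{p,z(p)\}$. Hence $v$ is a state.

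Moves change only arcs ending at or after $q$, so they preserve (H). A move can involve a point beyond $2n$ in three ways.

1. The record $j$ is the right endpoint of a tail arc. Then the tail arcs ending before $j$ start before $p$. Replacing the left endpoint $c$ by $p$ preserves their order.
2. The record $j$ is the left endpoint of a tail arc. Then no tail arc starts between $q$ and $j$. Replacing $j$ by $q$ preserves the order.
3. We have $j>2n+m$. Then $j=2n+m+1$ and all tail arcs start before $p$. The move appends the tail arc $(p,j)$, and in type D also $(q,j+1)$.

For $v_S$, case 3 forces $S=\{j\}$. Since tail arcs are not nested, case 1 can occur only for $j_s$ and case 2 only for $j_1$. The tail then changes exactly as just described. So (T) is preserved.

In each resulting involution, either $q$ is not a right endpoint, or its arc starts at or after $p$. This gives the last claim. ∎

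Call $\kappa_A(i,j)\ge\kappa_z(i,j)$ *condition $(i,j)$*. By symmetry only the conditions with $i\le j$ matter. For these, $\kappa_z(i,j)$ counts the arcs $(c,d)$ with $c\le i\le j<d$.

**Lemma 4.** *If $z$ is a $q$-prestate, then $Z_z$ is cut out as a set by the conditions $(i,j)$ with $i\le j$ and $q-1\le j\le2n$. If $z$ has step $(p,q)$, the conditions $(i,q-1)$ with $i<p-1$ may be omitted.*

*Proof.* The function $\kappa_A$ is nondecreasing in $i$ and nonincreasing in $j$, and changes by at most 1 at each increment. In type D we also have $\kappa_A(j,j)\equiv j\equiv\kappa_z(j,j)\pmod2$. Suppose $A$ satisfies the listed conditions.

Let $j>2n$ and $i'=\min(i,2n)$. By (T), the tail arcs contribute
$$\max\bigl(0,\ \kappa_z(i',2n)-(j-2n)\bigr)\le\kappa_A(i,j)$$
to $\kappa_z(i,j)$. The only other possible contribution is an arc $(j,j+1)$ in type D, with $i=j$. Parity then supplies the extra 1.

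Let $j<q-1$ and put $\lambda(i)=\kappa_z(i,q-1)$, so that $\kappa_A(i,j)\ge\lambda(i)$. We have $\kappa_z(i,j)=\lambda(i)$ unless, in type D, some arc satisfies $c\le i\le j<d<q$. In that case $\kappa_z(i,j)=\lambda(i)+1$. Parity gives $\kappa_A(d-1,d-1)\ge\lambda(d-1)+1$. By (H), every point strictly between $c$ and $d$ starts an arc ending at or after $q$. Therefore
$$\kappa_A(i,j)\ge\kappa_A(i,d-1)\ge\lambda(d-1)+1-(d-1-i)=\lambda(i)+1.$$

For the last claim, if $i<h$ then $\kappa_z(i,q-1)=\kappa_z(i,q)$. If $h\le i<p-1$ then $\kappa_z(i,q-1)=\kappa_z(p-1,q-1)-(p-1-i)$. In either case condition $(i,q-1)$ follows from a retained condition. ∎

### 4.2. Transfer from matrices to $X$

Let $\mathcal S\subset\mathcal M$ consist of the matrices whose upper left $2n\times2n$ block has the form
$$\begin{pmatrix}A_0&\epsilon\,\mathrm{Id}\\ \mathrm{Id}&A_1\end{pmatrix}.$$
The action map $\mathbf B\times\mathcal S\to\mathcal M$ is smooth. Indeed, an upper triangular element $\operatorname{diag}(\gamma_0,\gamma_1,0)$ of the Lie algebra changes the identity block by $\gamma_0+\gamma_1^{\mathsf T}$, which is arbitrary.

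Define $\psi:\mathcal S\to X$ by the classical generating-family construction
$$\psi(A)=\{(y+A_1x,\ x):\ y\in F^n,\ x=-\epsilon A_0y\}.$$
The map $(A_0,A_1)\mapsto(\psi(A),A_1)$ is an isomorphism onto the set of pairs $(V,A_1)$ with $V$ transverse to $\{(A_1x,x)\}$. Every $V\in X$ is transverse to this subspace for general $A_1$. Every $2n\times2n$ block extends to an element of $\mathcal M$. So $\mathcal S$ is an open subset of $X\times\mathbb A^N$ for some $N$, and $\psi$ is the projection and is surjective.

For $n\le j\le2n$ and $i\le2n$, the map $(y,x)\mapsto(y+A_1x,x)$ gives an isomorphism
$$\mathcal K_A(i,j)\cong\psi(A)\cap E[j-n+1,i].\tag{3}$$
To see this, note that the first $n$ equations say $x=-\epsilon A_0y$. The next $j-n$ equations kill the first $j-n$ coordinates of $y+A_1x$. The support conditions agree, since for $i\le n$ both force $x=0$.

By Lemma 4 and (3), every prestate satisfies
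$$\psi^{-1}(\Pi_z)=Z_z\cap\mathcal S.\tag{4}$$
Both sides are reduced, by smoothness. Thus $\Pi_z$ is empty or of pure codimension $\ell(z)$, and $\Pi_z^\circ=\psi(O_z\cap\mathcal S)$ is open and dense in it. For a cycle $(c,d)$ of a state with $n<d\le2n$, the pivot descends to $\Pi_z^\circ$:
$$\varphi_{cd}(V)=\xi_{d-n}/\xi_c,\qquad\xi\in V\cap E[d-n,c],\quad\xi_c\ne0.\tag{5}$$

If a prestate is not a state, then $\Pi_z=\emptyset$. Indeed, the first tail arc is a longest one, so there is an arc $(c,d)$ with $d-c>n$ and $d\le2n+1$. Condition $(c,d-1)$ then requires a nonzero vector in $E[d-n,c]=0$.

### 4.3. The degeneration

The definition of $u_{pq}(t)$ gives two facts.

- **(U1)** It preserves $E[a,i]$ for $p\le i\le q$. On this space its only effect is $\xi_p\mapsto\xi_p+t\xi_a$.
- **(U2)** It preserves $E[a',i]$ for $a<a'\le n+1$. On this space it changes only $\xi_q$.

Call a condition $(i,j)$ with $i\le j\le2n$ *later* than $(p,q)$ if $j\ge q$, or if $j=q-1$ and $i\ge p$. By (U1) and (U2), later conditions are $u_{pq}$-invariant. Lemma 4 now gives part (2) of Theorem A. It also shows that a final state defines $X^J$.

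We prove irreducibility and part (3) by descending induction on the step. Let $z$ have step $(p,q)$ and sweep $v$. By induction $\Pi_v$ is irreducible. Put $\rho=\kappa_v(p-1,q)$.

The functions $\kappa_z$ and $\kappa_v$ agree at all later conditions. Lemmas 3 and 4 therefore give
$$\Pi_z=\{V\in\Pi_v:\dim V\cap E[a,p-1]\ge\rho+1\}.\tag{6}$$
Both functions equal $\rho+1$ at $(p,q-1)$, and both equal $\rho$ at $(p,q)$ and $(p-1,q)$. Hence
$$\Omega=\{V\in\Pi_v:\ \dim V\cap E[a,p]=\rho+1,\ \ \dim V\cap E[a+1,p]=\rho\}$$
is open in $\Pi_v$ and contains both $\Pi_v^\circ$ and $\Pi_z^\circ$. It is $u_{pq}$-stable.

On $\Omega$ we have $V\cap E[a+1,p]=V\cap E[a+1,p-1]$. So the formula
$$\theta(V)=\xi_p/\xi_a,\qquad\xi\in V\cap E[a,p],\quad\xi_a\neq0,$$
defines a regular function on $\Omega$. By (U1), (5) and (6),
$$\theta(u_{pq}(t)V)=\theta(V)+t,\qquad\theta=1/\varphi_{pq}\text{ on }\Pi_v^\circ,\qquad\theta^{-1}(0)=\Omega\cap\Pi_z.$$
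Thus $\Omega\cong\mathbb A^1\times(\Omega\cap\Pi_z)$. It follows that $\Pi_z$ is nonempty and irreducible, and that its translates sweep out $\Pi_v$.

It also follows that the closure in $\mathbb P^1\times X$ of the family $u_{pq}(t)\Pi_z$ is the closure of the graph of $\theta$. The limit cycle is therefore $\operatorname{div}_0\varphi_{pq}$ on $\Pi_v$. Pull back to $\mathbf B\times\mathcal S$ and apply Lemma 2 and (4). The cycle is $\sum\mu_j\Pi_{v_j}$, and the terms that are not states are empty. This proves part (3).

### 4.4. The initial state

In type D the number of remaining points in each of $[1,n]$, $[n+1,2n]$ and $[2n+1,4n]$ is even. So $z_{IK}$ is a prestate in both types. It is a state because $k_r\le i_r$ and $r\le k'_r$. Conditions $(i_r,n)$ and $(n+k'_r,2n)$ show that $\Pi_{z_{IK}}\subset X_I\cap X^K$.

We compute $\ell(z_{IK})$. Any two arcs $(i_r,n+k_r)$ cross, as do any two tail arcs. The arc $(i_r,n+k_r)$ crosses $k_r-r$ tail arcs. In type D each additional arc $(c,d)$ has exactly $d-c-1$ crossings, so contributes zero. This gives
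$$\ell(z_{IK})=\sum(n-i_r+\delta)+\sum(n-k'_r+\delta).$$
The two irreducible varieties have equal dimension, so they coincide. This proves part (1). ∎

## 5. Proof of Theorems B and A(4)

In this section $F=\mathbb C$.

### 5.1. Equivariant cohomology

The closure of the graph of $\theta$ maps $T$-equivariantly to $\mathbb P\langle e_a,e_p\rangle$, and birationally to $\Pi_v$. On this projective line, $[0]-[\infty]=t_p-t_a=\alpha_{pq}$. Pulling back and pushing forward gives
$$[\Pi_z]=\alpha_{pq}[\Pi_v]+\sum_{\text{children}}\mu_j[\Pi_{v_j}].$$
Iterating expands $[X_I][X^K]$ in the basis $[X^J]$ as a sum over games. The bases $[X_J]$ and $[X^J]$ are dual. So the coefficient of $[X^J]$ is $\int_X[X_I][X_J][X^K]$, which is also the coefficient of $[X_K]$ in $[X_I][X_J]$. This proves B(1).

### 5.2. The limit scheme in type D

Let $\mathfrak a_w$ be the homogeneous prime ideal of the closure of $Z_w$ in the space of all alternating matrices. Let $R$ be the coordinate ring of that space. We use the following part of the main results of Marberg and Pawlowski [MP1].

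**(F3)** There are a term order and monomial ideals $\mathfrak m(i,j,\kappa)$, independent of $w$, such that
$$\operatorname{in}(\mathfrak a_w)=\sum_{i\le j}\mathfrak m\bigl(i,j,\kappa_w(i,j)\bigr).$$
This initial ideal is the Stanley–Reisner ideal of a shellable complex. In particular $R/\mathfrak a_w$ is Cohen–Macaulay.

In type D the curves of Lemma 1 are lines, so $Z_v$ is regular in codimension one. Hence $Z_v$ is normal, and by (4) so is $\Pi_v$.

**Lemma 5.** $\kappa_{v_S}=\max_{j\in S}\kappa_{v_j}$.

*Proof.* Put $P_j=[p,v(j))\times[q,j)$ and $P_S=\bigcup_{j\in S}P_j$. In the permutation matrix, replace the entries
$$(p,q),(c_1,j_1),\dots,(c_s,j_s)\quad\text{by}\quad(c_1,q),(c_2,j_1),\dots,(p,j_s).$$
This lowers the number of entries weakly northwest of a box by 1 on $P_S$, and leaves it unchanged elsewhere. The transposed entries behave in the same way. So
$$\kappa_{v_S}=\kappa_v+\mathbf 1_{P_S}+\mathbf 1_{P_S^{\mathsf T}}.$$
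Suppose a box lies in $P_j\cap P_l^{\mathsf T}$ with $j,l\in S$. Then $v(j),v(l)>q$, so both moves are M2. The box then lies in $[q,e)^2=P_e\cap P_e^{\mathsf T}$ for $e=\max(j,l)$. Thus the value of $\kappa_{v_S}$ at each box is attained by a single $v_j$. ∎

By Lemma 5 and (F3), $\operatorname{in}(\mathfrak a_{v_S})=\sum_{j\in S}\operatorname{in}(\mathfrak a_{v_j})$. Consider the complex of alternating restriction maps
$$R\to\bigoplus_{|S|=1}R/\mathfrak a_{v_S}\to\bigoplus_{|S|=2}R/\mathfrak a_{v_S}\to\cdots\to0.$$
Its Gröbner degeneration is the same complex for the initial ideals. That complex is exact except at $R$, because the part belonging to each monomial is the augmented cochain complex of a simplex. By semicontinuity in each degree, the original complex is also exact except at $R$.

Let $D$ be the reduced union of the $\Pi_{v_j}$. Pull the complex back to $\mathbf B\times\mathcal S$, and use (4) and the faithful flatness of $\psi$. We obtain an exact sequence
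$$0\to\mathcal O_D\to\bigoplus_{|S|=1}\mathcal O_{\Pi_{v_S}}\to\bigoplus_{|S|=2}\mathcal O_{\Pi_{v_S}}\to\cdots\to0.$$

On the normal variety $\Pi_v$ we have $\operatorname{div}\theta=\Pi_z-D$. So multiplication by $\theta$ identifies the ideal sheaf of $D$ with that of $\Pi_z$. The function $\theta$ has weight $-\alpha_{pq}$. Therefore
$$[\mathcal O_{\Pi_z}]=(1-e^{-\alpha_{pq}})[\mathcal O_{\Pi_v}]+e^{-\alpha_{pq}}[\mathcal O_D],\qquad[\mathcal O_D]=\sum_{S\ne\emptyset}(-1)^{|S|-1}[\mathcal O_{\Pi_{v_S}}].\tag{7}$$
Forgetting $T$ shows that $D$ has the same Hilbert polynomial as the flat limit, which contains it. They are therefore equal, proving A(4).

### 5.3. Structure constants

Put $\tau_K=-\sum_{i\notin K}t_i$. This is the value of $\tau$ on $z_{IK}$ and on any final state with output $K$. Write
$$[\mathcal O_{X_I}][\mathcal O_{X^K}]=[\mathcal O_{X_I\cap X^K}]=\sum_Jd_J[\mathcal O_{X^J}].$$
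A state and its sweep have the same $\tau$. So by (7), the total weight of the K-games with output $J$ is $e^{\tau_J-\tau_K}d_J$.

Under the Euler pairing, the basis dual to $[\mathcal O_{X_K}]$ is $[\mathcal O_{X^K}(-\partial X^K)]$, and likewise with the two Borel subgroups exchanged [GK]. Let $L$ be the ample generator of $\operatorname{Pic}X$, linearized so that its fibre at the point $X_K\cap X^K$ has weight $-\tau_K$.

Since $X$ is minuscule, the spinor coordinate of this point cuts out the reduced boundaries of both $X^K$ and $X_K$. Both boundary ideal sheaves are therefore restrictions of $e^{-\tau_K}L^{-1}$. Put
$$\chi_0=\chi\bigl([\mathcal O_{X_I}][\mathcal O_{X_J}][\mathcal O_{X^K}][L^{-1}]\bigr).$$
The required structure constant is $e^{-\tau_K}\chi_0$, while $d_J=e^{-\tau_J}\chi_0$. This proves B(2).

For B(3), use the three cases in the proof of Lemma 3. In case 3, $\beta_S=0$. Otherwise $\beta_S=t_{p'}+t_{q'}$, where

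- $p'=c_s$ if case 1 occurs, and $p'=p$ if not;
- $q'=j_1$ if case 2 occurs, and $q'=q$ if not.

Here $n<q'\le2n$, and $0<q'-p'\le j_s-p\le n$ because $v_S$ is a state. So $\beta_S$ is zero or a root of $B^-$.

It remains to check signs. In type D the sum $\sum(d-c-1)$ is twice the number of crossing or nested pairs, so $\ell\equiv\operatorname{cr}\pmod2$. Now $(-1)^{\operatorname{cr}}$ is the sign of the word listing each arc as its left endpoint followed by its right endpoint. Passing from $v$ to $v_S$ permutes the letters $q,j_1,\dots,j_s$ of this word cyclically. Hence $\ell(v_S)\equiv\ell(z)+|S|-1\pmod 2$. Also $\ell(v)=\ell(z)-1$. The signs along a K-game therefore multiply to the stated sign. ∎

## 6. Proof of Theorem C

### 6.1. The induction

For $g\in G^r$ and $\mathbf I=(I_1,\dots,I_r)$, put $Y=\bigcap_ig_iX_{I_i}$. Call $\mathbf I$ *complementary* to a state $z$ if $\sum\operatorname{codim}X_{I_i}=\dim\Pi_z$. Let $N(z,\mathbf I)$ be the corresponding intersection number.

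The dimension part of Kleiman's theorem [Kl] holds in every characteristic. It gives a dense open set $\mathcal G\subset G^r$ on which every complementary intersection $Y\cap\Pi_z$ is finite and contained in $\Pi_z^\circ$.

For $g\in\mathcal G(F)$, call $z$ *split* if each such intersection has at least $N(z,\mathbf I)$ distinct $F$-points. These are then all its geometric points, and each has multiplicity one. So the intersection is transverse [Fu, §8.2].

We prove the following by induction on $r$.

**P(r).** For some $g\in G(F)^r$, all complementary intersections $Y\cap X^K$ are transverse and consist of $F$-points.

Taking $X^K=X$ gives the theorem, and P(0) is trivial. To prove P(r+1), it suffices to find $g\in\mathcal G(F)$ for which every $z_{IK}$ is split, and then set $g_{r+1}=1$.

Each condition we impose on $g$ below asks for an $F$-point of a scheme of finite type, which records $g$, the distinct intersection points, and certain square roots. Since $F$ is large, it suffices each time to satisfy the condition over $F((s))$.

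First deform the element given by P(r), over $F[[s]]$, so that its generic point lies in $\mathcal G$. The transverse points lift by Hensel's lemma. So there is $g\in\mathcal G(F)$ for which all final states are split.

We now go backwards through the steps. At each stage we split, simultaneously, all states occurring at that stage in the degeneration of any Richardson variety.

Suppose this has been done just after the step $(p,q)$. Put
$$t=(-1)^qs^{-2},$$
and replace every $g_i$ by $u_{pq}(-t)g_i$. The new tuple lies in $\mathcal G(F((s)))$, because $t$ is transcendental and the old tuple lies in $\mathcal G$. States unaffected by this step remain split, since their varieties are $u_{pq}$-stable.

Let $z$ have step $(p,q)$ and sweep $v$. Let $Y$ be formed with the old tuple. We must find
$$N(z,\mathbf I)=\sum\mu_jN(v_j,\mathbf I)$$
points $V'\in Y\cap\Pi_v^\circ$ over $F((s))$ with $\varphi_{pq}(V')=1/t$. The points $u_{pq}(-t)V'$ then split $z$.

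Let $w=v_j$ be a child and let $V\in Y\cap\Pi_w^\circ$. Since $F$ is infinite, $V$ lifts to an $F$-point $b^{\mathsf T}Wb$ of $O_w\cap\mathcal S$. By (4), $V$ lies on no other child. Choose a local section $\sigma$ of $\psi$ through this lift. By smoothness, on the formal neighbourhood of $V$ in $Y$ we can write
$$\sigma(V')=b(V')^{\mathsf T}\,\iota(V')\,b(V'),\qquad\iota(V')\in N_W.$$
Since $Y$ is transverse to $\Pi_w$, the map $\iota$ is an isomorphism onto the formal neighbourhood of $W$ in $N_W$.

This identifies $Y\cap\Pi_v$ with the curve $\Gamma$ of Lemma 1. By (2), it preserves all pivots up to units, and pivots at fixed points up to squares of units. Hensel's lemma and the table now give $\mu_j$ solutions of $\varphi_{pq}=(-1)^qs^2$ specializing to $V$, provided that for each M4 move
$$-\eta_c/\eta_q\ \text{ is a square if }p<q,\qquad(-1)^q\eta_c\ \text{ is a square if }p=q.\tag{8}$$
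There are no M4 moves in type D, so that case is complete.

### 6.2. Square classes in type C

We secure (8) by strengthening the backward induction. Let $f_q(z)$ be the first point after $q$ that is not a right endpoint of an arc of $z$. For $V\in\Pi_z^\circ$ and $n\le q\le2n$, consider the following condition.

**$(\mathrm A_q)$** If $f=f_q(z)$ is fixed by $z$ and $f\le2n$, then $(-1)^q\varphi_{ff}(V)$ is a square.

We require the following of all the intersection points.

> Just before the step $(p,q)$, condition $(\mathrm A_{q-1})$ holds. If $q$ is not a right endpoint of the state, then $(\mathrm A_q)$ holds as well.

Thus just after the step $(q,q)$ we may assume $(\mathrm A_q)$. For $q=2n$ this is vacuous.

**The available moves.** During the steps with second coordinate $q$, every left endpoint greater than $q$ belongs to a tail arc. This holds initially, and the steps create left endpoints only at or before $q$.

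Let $v$ be a sweep occurring at such a step, and put $f=f_q(v)$. We need two facts.

**(i)** *In an M4 move, $c=f\le2n$.*

The arc $(c,j)$ is a tail arc, and $f\le c$. Suppose $f<c$. If $f$ is fixed, then $e=f$ contradicts the record property of $j$. Otherwise $f$ starts a tail arc. Then $v(f)<j$ by (T), and $e=v(f)$ contradicts the record property.

**(ii)** *If $f$ is fixed, every move is M1, or is M3 with $j=f$.*

Fact (i) excludes M4. A move M2 or M3 has $v(j)\ge j\ge f$, so the record property forces $j=f$.

**States unaffected by the step.** By (5), (U1) and (U2), translation by $u_{pq}(-t)$ preserves $\varphi_{ff}$ for $f>q$. It also preserves $\varphi_{qq}$ if $p<q$. So for $p<q$ the required conditions persist.

If $p=q$, then $q$ is not a right endpoint of an unaffected state, and $(\mathrm A_q)$ persists. If $q$ is a left endpoint, $(\mathrm A_{q-1})$ is vacuous. If $q$ is fixed, then $1/\varphi_{qq}$ becomes
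$$1/\varphi_{qq}-t=(-1)^{q-1}s^{-2}\bigl(1+O(s^2)\bigr),$$
which gives $(\mathrm A_{q-1})$.

**States with step $(p,q)$.** We first verify (8). Let $w$ be an M4 child. By (i), $f_q(w)=c\le2n$, and $c$ is fixed by $w$. Also $q$ is not a right endpoint of $w$. So $(\mathrm A_q)$ says that $(-1)^q\eta_c$ is a square. If $p<q$, then $q$ is also fixed by $w$, and $(\mathrm A_{q-1})$ says that $(-1)^{q-1}\eta_q$ is a square. This proves (8), so $z$ is split.

Since $q$ is a right endpoint of $z$, it remains only to check $(\mathrm A_{q-1})$ for $z$. We have $f_{q-1}(z)=f_q(v)=f$, and we may assume that $f$ is fixed and $f\le2n$. Translation preserves $\varphi_{ff}$, so we compute it at $V'$, using the table in Lemma 1. By (ii) there are three cases. All equalities below are modulo squares.

- **M1.** Here $p<q$, $f_{q-1}(w)=f$ and $f\notin\Delta$. So $\varphi_{ff}(V')=\eta_f=(-1)^{q-1}$, by $(\mathrm A_{q-1})$ for $w$.
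- **M3 with $p<q$.** Here $q$ is fixed by $w$. So $\varphi_{ff}(V')=\eta_q=(-1)^{q-1}$, again by $(\mathrm A_{q-1})$ for $w$.
- **M3 with $p=q$.** Here $\varphi_{ff}(V')=-1/\varphi_{qq}(V')=-t=(-1)^{q-1}$.

This completes the backward induction and the proof of Theorem C. ∎

## References

- [AGM] D. Anderson, S. Griffeth, E. Miller, *Positivity and Kleiman transversality in equivariant K-theory of homogeneous spaces*, J. Eur. Math. Soc. 13 (2011).
- [BR] A. Buch, V. Ravikumar, *Pieri rules for the K-theory of cominuscule Grassmannians*, J. Reine Angew. Math. 668 (2012).
- [C] I. Coskun, *A Littlewood–Richardson rule for two-step flag varieties*, Invent. Math. 176 (2009).
- [CTY] E. Clifford, H. Thomas, A. Yong, *K-theoretic Schubert calculus for OG(n,2n+1) and jeu de taquin for shifted increasing tableaux*, J. Reine Angew. Math. 690 (2014).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
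- [GK] W. Graham, S. Kumar, *On positivity in T-equivariant K-theory of flag varieties*, IMRN (2008).
- [Gr] W. Graham, *Positivity in equivariant Schubert calculus*, Duke Math. J. 109 (2001).
- [HMP1] Z. Hamaker, E. Marberg, B. Pawlowski, *Transition formulas for involution Schubert polynomials*, Selecta Math. 24 (2018); arXiv:1609.09625.
- [HMP2] Z. Hamaker, E. Marberg, B. Pawlowski, *Schur P-positivity and involution Stanley symmetric functions*, IMRN (2019).
- [I] F. Incitti, *The Bruhat order on the involutions of the symmetric group*, J. Algebraic Combin. 20 (2004).
- [Kl] S. Kleiman, *The transversality of a general translate*, Compositio Math. 28 (1974).
- [Kn] A. Knutson, *Schubert calculus and shifting of interval positroid varieties*, arXiv:1408.1261.
- [LR] C. Li, V. Ravikumar, *Equivariant Pieri rules for isotropic Grassmannians*, arXiv:1406.4680.
- [MP1] E. Marberg, B. Pawlowski, *Gröbner geometry for skew-symmetric matrix Schubert varieties*, Adv. Math. 405 (2022).
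- [MP2] E. Marberg, B. Pawlowski, *On some properties of symplectic Grothendieck polynomials*, J. Pure Appl. Algebra 225 (2021).
- [Po] F. Pop, *Embedding problems over large fields*, Ann. of Math. 144 (1996).
- [Pr] P. Pragacz, *Algebro-geometric applications of Schur S- and Q-polynomials*, Lecture Notes in Math. 1478 (1991).
- [Pu] K. Purbhoo, *Reality and transversality for Schubert calculus in OG(n,2n+1)*, Math. Res. Lett. 17 (2010).
- [PY] O. Pechenik, A. Yong, *Equivariant K-theory of Grassmannians*, Forum Math. Pi 5 (2017).
- [RS] R. Richardson, T. Springer, *The Bruhat order on symmetric varieties*, Geom. Dedicata 35 (1990).
- [RYY] C. Robichaux, H. Yadav, A. Yong, *Equivariant cohomology, Schubert calculus, and edge labeled tableaux*, arXiv:1908.11224.
- [So] F. Sottile, *Enumerative real algebraic geometry*, arXiv:math/0107179.
- [St] J. Stembridge, *Shifted tableaux and the projective representations of symmetric groups*, Adv. Math. 74 (1989).
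- [V1] R. Vakil, *A geometric Littlewood–Richardson rule*, Ann. of Math. 164 (2006); arXiv:math/0302294.
- [V2] R. Vakil, *Schubert induction*, Ann. of Math. 164 (2006).
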